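\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ot}{\mathbin{\overline\otimes}}
\newcommand{\U}{\mathcal U}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\MM}{\mathbb M}

\title[$L_p$-spaces, $0<p<1$, and finite index]
{$L_p$-spaces, $0<p<1$, determine type III factors and factors with
property $\Gamma$ up to finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L52; Secondary 46A16, 46L36, 46L37}
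\keywords{Noncommutative $L_p$-space, quasi-Banach space, isomorphic
classification, type III factor, property $\Gamma$, finite index}

\begin{document}
\begin{abstract}
Let $0<p<1$, and let $M$ and $N$ be arbitrary type III factors with
separable preduals. We prove that $L_p(M)$ and $L_p(N)$ are linearly
isomorphic if and only if $M$ or its opposite is isomorphic to a finite
index subfactor of $N$. The same holds for McDuff $\mathrm{II}_1$ factors,
and a stable version holds for all $\mathrm{II}_1$ factors with property
$\Gamma$. The factors need not be injective, and the maps need not be
completely bounded. The proof rests on a noncommutative form of Kalton's
representation theorem, valid for every bounded operator on $L_p(M)$.
\end{abstract}
\maketitle

\section{Introduction}

The spaces $L_p(0,1)$ with $0<p<1$ admit far fewer operators than those
with $p\ge1$. Kalton~\cite{Kalton} proved that every bounded operator on
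such a space is a countable sum of weighted composition operators. This has
no effect on the classification of atomless separable commutative
$L_p$-spaces, since there is only one of them. For von Neumann algebras it
suggests that $L_p(M)$ should remember much more of $M$ when $p<1$.
We write $X\approx Y$ if the complex quasi-Banach spaces $X$ and $Y$ are
linearly isomorphic.

For $1\le p<\infty$, $p\ne2$, Haagerup, Rosenthal and Sukochev~\cite{HRS}
classified the separable $L_p$-spaces of hyperfinite semifinite algebras.
They also showed that all hyperfinite factors of type
$\mathrm{III}_\lambda$, $0<\lambda\le1$, give a single isomorphism class.
Huang and Sukochev~\cite{HS} separated type III algebras from semifinite
ones, as had been asked in \cite{HRS} and \cite[Problem~10.9]{PX}.
Gao, Huang and Zhu~\cite{GHZ} then classified the hyperfinite type III case
for $p\ge1$ by Markov maps between flows of weights. The earlier work of
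Haagerup and Musat~\cite{HM} concerned complete isomorphisms of preduals.

The isomorphisms in these papers are built from conditional expectations,
which are usually unbounded on $L_p$ for $p<1$. In that range the
literature known to us distinguishes only broad classes of algebras: finite
from infinite~\cite{SX}, and semifinite from type III~\cite{HS}. This
leaves the classification problem itself.
\begin{quote}
Let $0<p<1$. For which pairs of factors $M,N$ is $L_p(M)\approx L_p(N)$?
\end{quote}
We solve it for all type III factors and all McDuff $\mathrm{II}_1$ factors
with separable preduals. A subfactor $M\subset N$ has \emph{finite index}
if there are a normal conditional expectation $E:N\to M$ and $\delta>0$
such that $E(y)\ge\delta y$ for all $y\in N_+$.

\begin{theorem}\label{thm:III}
Let $0<p<1$, and let $M,N$ be type III factors with separable preduals.
The following are equivalent.
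\begin{enumerate}
\item $L_p(M)\approx L_p(N)$.
\item $L_p(M)$ is isomorphic to a complemented subspace of $L_p(N)$.
\item $M$ or $M^{\op}$ is isomorphic to a finite index subfactor of $N$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:II}
Let $0<p<1$, and let $M,N$ be $\mathrm{II}_1$ factors with property
$\Gamma$ and separable preduals. Then $L_p(M)$ is isomorphic to a
complemented subspace of $L_p(N)^n$ for some $n$ if and only if $M$ or
$M^{\op}$ is isomorphic to a finite index subfactor of an amplification
$N^t$, $0<t<\infty$. If $M$ and $N$ are McDuff, these conditions are
equivalent to $L_p(M)\approx L_p(N)$.
\end{theorem}

Both results follow from a description of all bounded operators. We call a
factor with separable predual \emph{admissible} if it is of type III, or of
type $\mathrm{II}_1$ with property $\Gamma$. A normal $*$-homomorphism or
$*$-antihomomorphism $\pi$ from a factor to $B$ is \emph{expected} if it is
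zero or if there is a faithful normal conditional expectation from
$\pi(1)B\pi(1)$ onto its range. We view $L_p(N)$ as the upper left corner
of $L_p(N\ot B(\ell_2))$.

\begin{theorem}\label{thm:rep}
Let $0<p<1$, let $M$ be an admissible factor, and let $N$ be a von Neumann
algebra with separable predual. Let $T:L_p(M)\to L_p(N)$ be bounded and
linear, and let $\xi,\eta\in L_{2p}(M)$. There are an expected homomorphism
$\pi_1$ and an expected antihomomorphism $\pi_2$ from $M$ to
$N\ot B(\ell_2)$, and $a_i,b_i\in L_{2p}(N\ot B(\ell_2))$, such that
\[
 T(\xi x\eta)=a_1\pi_1(x)b_1+a_2\pi_2(x)b_2\qquad(x\in M).
\]
\end{theorem}

A semifinite algebra has no normal conditional expectation onto a type III
subalgebra~\cite{Tomiyama}. For factors and $p<1$, we therefore obtain the
following strengthening of the non-embedding theorem of~\cite{HS}.

\begin{corollary}
Let $0<p<1$, let $M$ be a type III factor and let $N$ be semifinite, both
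with separable preduals. Every bounded linear map from $L_p(M)$ to $L_p(N)$
is zero.
\end{corollary}

Our starting point is the method of Huang and Sukochev. They average an
operator over matrix unitary groups and pass to an ultraproduct, where the
unitaries act by automorphisms \cite[Proposition~4.5]{HS}. They exclude
disjoint sequences by comparing the rates $k^{1/p}$ and $k^{1/2}$, in the
spirit of \cite[Lemma~4.2]{HS} and \cite{RX}. They also exploit recurrence
in the discrete decomposition \cite[Lemma~4.8]{HS}. We use all three ideas,
but we average over a matrix algebra attached to a vector on which the
operator almost attains its norm. This is why hyperfiniteness is not
needed. Related two-index arrays occur in \cite{AL,GHZ}. A second variation
at the norming vector then produces $\pi_1$ and $\pi_2$ in an ultrapower.

Section~\ref{sec:key} carries out this construction.
Section~\ref{sec:descent} returns from the ultrapower to $N$, and
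Section~\ref{sec:index} derives the classification.

\section{Preliminaries}

\subsection{Notation and standard results}\label{sec:notation}

Throughout, $0<p<1$ and
\[
 \kappa=1/p-1>0,\qquad \gamma=\kappa+1/2 .
\]
Homomorphisms are normal and $*$-preserving, but need not be unital. We
write $s(x)$ for the support of a positive operator $x$, and $e_{ij}$ for
scalar matrix units.

For Haagerup spaces we refer to \cite{HJX,PX}. The space $L_q(A)$ consists
of measurable operators affiliated with the core $(\widetilde A,\tau)$, and
$L_1(A)=A_*$ through the functional $\tr$. For $0<q<\infty$,
\begin{equation}\label{eq:dist}
 \tau\bigl(1_{(t,\infty)}(|x|)\bigr)=t^{-q}\|x\|_q^q
 \qquad(x\in L_q(A),\ t>0).
\end{equation}
Besides H\"older's inequality and the $p$-triangle inequality, we use the
following facts. If $y^*y\le x^*x$, then $y=cx$ for a contraction $c\in A$.
We have $xy=0$ exactly when the right support of $x$ is orthogonal to the
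left support of $y$. If $f$ is a projection and $\|fx\|_q=\|x\|_q$, then
$fx=x$. If a bounded net $c_i$ tends strongly to zero, then
$\|c_ix\|_q\to0$. The Mazur maps $u|x|\mapsto u|x|^{q/r}$ are uniformly
continuous on bounded sets \cite[Lemma~3.2]{Raynaud}. Factoring
$|x^*|^{q/2}$ out of $x$ and applying H\"older's inequality gives
\begin{equation}\label{eq:state}
 \|cx\|_q\le\tr(|x^*|^qc^*c)^{1/2}
 \qquad(c\in A,\ \|x\|_q=1,\ q\le2).
\end{equation}
Elements $x,y$ are \emph{disjoint} if $x^*y=xy^*=0$. The spaces
$L_q(A^{\op})$ are the spaces $L_q(A)$ with the reversed product.

For a general algebra $A$, a nonzero homomorphism $\pi:A\to B$ is called
expected if there is a normal unital positive map $E:B\to A$, with support
$\pi(1)$, such that
\begin{equation}\label{eq:bimod}
 E(\pi(x)y\pi(x'))=xE(y)x' .
\end{equation}
The pair $(\pi,E)$ induces isometries $L_q(A)\to L_q(B)$ which preserve
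products and adjoints. We denote them by $\pi$ too, so that
$\pi(\varphi)=\varphi\circ E$ on $L_1(A)$. Suppose that $A$ is a factor and
that $E$ is any nonzero normal positive map satisfying \eqref{eq:bimod}.
Then $E(1)$ is a scalar, the support $z$ of $E$ commutes with $\pi(A)$, and
$\pi(\cdot)z$ is expected. Subrepresentations, countable direct sums and
compositions of expected homomorphisms of factors are expected. We treat
antihomomorphisms of $A$ as homomorphisms of $A^{\op}$.

Fix a free ultrafilter $\U$ on $\mathbb N$. By Raynaud's
theorem~\cite{Raynaud}, there is a von Neumann algebra $A^\U$ such that
$L_q(A^\U)$ is the ultrapower of $L_q(A)$ for all $0<q<\infty$. Bounded
sequences in $A$ form a weak$^*$ dense subalgebra of $A^\U$. Products,
adjoints and Mazur maps are computed coordinatewise. A sequence of
automorphisms of $A$ induces an automorphism of $A^\U$.

The diagonal maps $L_q(A)\to L_q(A^\U)$ are induced by an expected
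homomorphism. So are the coordinatewise inclusions
$L_q(A^\U)\to L_q(B^\U)$ when $A\subset B$ has a faithful normal
expectation. Indeed, let $j$ be the map on $L_1$. Let $\iota$ be the
diagonal map in the first case, and the adjoint of coordinatewise
restriction in the second. Then $j^*$ is $\iota$-bimodular, and we cut
$\iota$ by the support of $j^*$. The resulting map is normal because $j^*$
is a faithful normal left inverse for it.

\subsection{Two equality cases}

Equality cases of the following kind are well known; compare
\cite[Appendix]{RX}. We include proofs of the forms that we need.

\begin{lemma}\label{lem:triangle}
If $\|x+y\|_p^p=\|x\|_p^p+\|y\|_p^p$ in $L_p(A)$, then $x$ and $y$ are
disjoint.
\end{lemma}

\begin{proof}
Writing $x+y$ as a row times a column gives
$\|x+y\|_p^2\le\||x^*|+|y^*|\|_p\,\||x|+|y|\|_p$. Thus we may assume that
$x,y\ge0$. Put $d=x+y$. By \eqref{eq:dist},
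$\tau(a(1+a)^{-1})=c_p\|a\|_p^p$ on $L_p(A)_+$, with $0<c_p<\infty$. Now
\[
 \tau(d(1+d)^{-1})=\tau(x^{1/2}(1+d)^{-1}x^{1/2})
                  +\tau(y^{1/2}(1+d)^{-1}y^{1/2}),
\]
and $(1+d)^{-1}$ is dominated by both $(1+x)^{-1}$ and $(1+y)^{-1}$. The
hypothesis therefore forces the positive operator
$(1+x)^{-1}-(1+d)^{-1}=(1+d)^{-1}y(1+x)^{-1}$ to annihilate $x^{1/2}$.
Hence $yx=0$.
\end{proof}

\begin{lemma}\label{lem:holder}
Let $0<r\le2$, $0<t<\infty$ and $1/q=1/r+1/t$. If
$\|a\|_r=\|b\|_t=\|ab\|_q=1$, then $|a|^r=|b^*|^t$. If moreover $r=t$ and
$ab\ge0$, then $b=a^*$.
\end{lemma}

\begin{proof}
We use the variational device behind Alberti's formula~\cite{Alberti}.
Put $z=ab$, $\varphi=|z^*|^q$ and $\psi=|a^*|^r$. For positive invertible
$c\in A$, \eqref{eq:state} gives
\[
 1=\|z^*z\|_{q/2}\le\|c^{-1}z\|_q\|ca\|_r
 \le\bigl(\varphi(c^{-2})\psi(c^2)\bigr)^{1/2}.
\]
Differentiation at $c=1$ yields $\varphi=\psi$, that is,
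$abb^*a^*=a|a|^{2r/t}a^*$. With $f=s(|a|)$ we obtain
$fbb^*f=|a|^{2r/t}$. Thus $\|fb\|_t=1$, so $fb=b$ and $|b^*|^t=|a|^r$.
The last assertion follows from the uniqueness of the polar decomposition
of $ab$.
\end{proof}

\subsection{Coefficients}

A \emph{coefficient} of a homomorphism or antihomomorphism $\pi:M\to B$ is
a map $x\mapsto a\pi(x)b$ with $a,b\in L_{2p}(B)$. We always arrange that
$a=a\pi(1)$ and $b=\pi(1)b$. A sum of coefficients of homomorphisms is a
coefficient of their direct sum. If $B$ is properly infinite, isometries
with orthogonal ranges move this direct sum back into $B$.

Part (b) of the next lemma is a form of the geometric mean of Pusz and
Woronowicz~\cite{PW}.

\begin{lemma}\label{lem:two}
Let $\pi_1,\pi_2:M\to B$ be homomorphisms with a common coefficient
$t=a_1\pi_1(\cdot)b_1=a_2\pi_2(\cdot)b_2$. Put
$\sigma=\pi_1\oplus\pi_2:M\to\MM_2(B)$.

\textup{(a)} If $t\ne0$, there is $0\ne v\in\pi_1(1)B\pi_2(1)$ with
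$\pi_1(x)v=v\pi_2(x)$ for all $x\in M$.

\textup{(b)} There are rows $c_1,c_2$ and columns $d_1,d_2$ over
$L_{2p}(B)$, with $\|c_i\|_{2p}=\|a_i\|_{2p}$ and
$\|d_i\|_{2p}=\|b_i\|_{2p}$, such that
\[
 a_i\pi_i(x)a_i^*=c_i\sigma(x)c_i^*,\qquad
 b_i^*\pi_i(x)b_i=d_i^*\sigma(x)d_i,\qquad
 c_1c_2^*\ge0,\qquad d_1^*d_2\ge0 .
\]
Moreover, $t=a\sigma(\cdot)b$ with $\|a\|_{2p}^2\le\|c_1c_2^*\|_p$ and
$\|b\|_{2p}^2\le\|d_1^*d_2\|_p$.
\end{lemma}

\begin{proof}
Let $\mathbf a$ be the row $(a_1,a_2)$ and $\mathbf b$ the column with
entries $b_1,b_2$. Let $e$ be the join of the right supports of
$\mathbf a\sigma(M)$, and $f$ the join of the left supports of
$\sigma(M)\mathbf b$. Both commute with $\sigma(M)$. Since
$\mathbf a\sigma(x)(e_{11}-e_{22})\sigma(x')\mathbf b=0$, we have
\[
 y:=ee_{11}f=ee_{22}f,\qquad t(x)=\mathbf a\,y\,\sigma(x)\mathbf b .
\]
If $f$ is diagonal, then $y=ye_{11}=ye_{22}$, so $y=0$. Otherwise the
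$(1,2)$-entry of $f$ is a nonzero intertwiner. This proves (a).

Put $g_i=ee_{ii}e$ and $k_i=fe_{ii}f$. Then $g_1$ commutes with $g_2=e-g_1$,
and $k_1$ commutes with $k_2=f-k_1$. Also
$\|(g_i+\varepsilon)^{-1/2}y(k_i+\varepsilon)^{-1/2}\|\le1$ for $i=1,2$ and
$\varepsilon>0$. The three lines theorem and a weak$^*$ limit as
$\varepsilon\to0$ give
$y=(g_1g_2)^{1/4}w(k_1k_2)^{1/4}$, where $w$ is a contraction commuting
with $\sigma(M)$. Take $c_i=\mathbf ag_i^{1/2}$, $d_i=k_i^{1/2}\mathbf b$,
$a=\mathbf a(g_1g_2)^{1/4}$ and $b=w(k_1k_2)^{1/4}\mathbf b$.
\end{proof}

\begin{lemma}\label{lem:anti}
Let $M$ be admissible. If $t:M\to L_p(B)$ is a coefficient of an expected
homomorphism and also of an antihomomorphism, then $t=0$.
\end{lemma}

\begin{proof}
Write $t=a\pi(\cdot)b=a'\pi'(\cdot)b'$, where $\pi'$ is the
antihomomorphism. We may replace $b$ by $\pi(x)b$ and $a'$ by $a'\pi'(x)$,
so it suffices to prove that $t(1)=0$. By \cite[Theorem~11.1]{HSt}, $M$ has
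a faithful normal state $\varphi$ whose centralizer is of type
$\mathrm{II}_1$. For every $n$, this centralizer contains unital matrix
units $(v_{ij})_{i,j\le n}$. In the core $\widetilde B$, put
\[
 g=1_{(\delta,\infty)}(\pi(\varphi)),\qquad
 f=1_{[0,K]}(aa^*+b^*b+a'a'^*+b'^*b').
\]
The projection $g$ has finite trace and commutes with each $\pi(v_{ij})$.
The operators $fa,bf,fa',b'f$ have norm at most $K^{1/2}$. They belong to
$L_2(\widetilde B,\tau)$ by \eqref{eq:dist}, because $2p<2$. Below,
$\|\cdot\|_{q,\tau}$ refers to the trace $\tau$ or $\Tr\otimes\tau$.

Let $C=\sum e_{ij}\otimes ft(v_{ij})f$. Since
$\sum e_{ij}\otimes\pi'(v_{ij})$ is a partial isometry,
$\|C\|_\infty\le K$. On the other hand,
$P=n^{-1}\sum e_{ij}\otimes\pi(v_{ij})$ is a projection, and $C=C_1+C_2$
with
\[
 C_1=n(1\otimes fag)P(1\otimes bf),\qquad
 C_2=n(1\otimes fa(1-g))P(1\otimes bf).
\]
The left support $l$ of $C_1$ has trace at most
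$(\Tr\otimes\tau)((1\otimes g)P)=\tau(g)/n$. Moreover,
$\|(1\otimes y)P\|_{2,\tau}\le n^{-1/2}\|y\|_{2,\tau}$. From
$C=lC+(1-l)C_2$ we obtain
\[
 \|ft(1)f\|_{1,\tau}\le\|C\|_{1,\tau}
 \le K\tau(g)/n+\|fa(1-g)\|_{2,\tau}\|bf\|_{2,\tau}.
\]
Let $n\to\infty$ and then $\delta\to0$. This gives $ft(1)f=0$. Letting
$K\to\infty$, we get $t(1)=0$.
\end{proof}

\section{The key result for the proof of Theorem~\ref{thm:rep}}
\label{sec:key}

By an \emph{extension} of $N$ we mean a von Neumann algebra containing $N$
unitally, together with a faithful normal conditional expectation onto $N$.

\begin{theorem}\label{thm:key}
Let $M$ be admissible, and let $N$ be properly infinite with separable
predual. Let $T:L_p(M)\to L_p(N)$ be bounded and linear, and let
$\xi,\eta\in L_{2p}(M)$. There is an extension $\cP$ of $N$ such that
$x\mapsto T(\xi x\eta)$ is the sum of a coefficient of an expected
homomorphism $M\to\cP$ and a coefficient of an expected antihomomorphism
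$M\to\cP$.
\end{theorem}

We keep these hypotheses throughout the section and assume that $\|T\|=1$.

\subsection{Norming vectors and the discrete decomposition}

For $\varphi\in L_1(\MM_n(M))_+$, put
\[
 F(\varphi)=\sup\|T(v\varphi^{1/p}w)\|_p^p ,
\]
where $v$ ranges over the contractive rows and $w$ over the contractive
columns with entries in $M$. We say that $\varphi$ is
\emph{$\varepsilon$-norming} if $F(\varphi)>(1-\varepsilon)\|\varphi\|_1$.
Such elements of $L_1(M)_+$ exist for every $\varepsilon>0$. The function
$F$ is positively homogeneous, uniformly continuous on bounded sets, and
countably subadditive on orthogonal sums. It takes the same value on
\emph{equivalent} elements $\varphi$ and $u\varphi u^*$, where $u$ is a
partial isometry with $u^*u\ge s(\varphi)$.

\begin{lemma}\label{lem:norming}
There are a faithful normal state $h\in L_1(M)$ and, for each $n$, a
countable partition of unity $(q_{n,i})_i$ by nonzero projections commuting
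with $h$, such that
\begin{enumerate}
\item $\sum_iq_{n,i}xq_{n,i}\to x$ strongly as $n\to\infty$, for every
$x\in M$;
\item every $hq_{n,i}\otimes1_{\MM_n}$ is $n^{-2}$-norming.
\end{enumerate}
\end{lemma}

\begin{proof}
If $M$ is of type $\mathrm{III}_1$, any two normal states are approximately
unitarily equivalent~\cite{CS}. Every nonzero $\varphi$ is then
$\varepsilon$-norming for all $\varepsilon$, and the trivial partition
works.

If $M$ is of type $\mathrm{II}_1$, let $B=M$ with its trace $\tau_B$. If
$M$ is of type $\mathrm{III}_\lambda$, $0\le\lambda<1$, we use the discrete
decomposition $M=B\rtimes_\theta\mathbb Z$, with implementing unitary $u$;
see \cite{Connes,CT} and \cite[Chapter~XII]{Takesaki}. Here $B$ is of type
$\mathrm{II}_\infty$, and $\tau_B\circ\theta\le\lambda_0\tau_B$ for some
$\lambda_0<1$. The center $Z(B)$ is trivial if $\lambda>0$. If $\lambda=0$,
it is diffuse and $\theta$ acts ergodically on it. We embed
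$L_1(B,\tau_B)$ in $L_1(M)$ by the canonical expectation. By the comparison
theory of weights in the same references, every element of $L_1(M)_+$ is
equivalent to an element of $L_1(B)_+$.

Fix $\delta>0$. Approximation by step functions and subadditivity give a
$\delta$-norming projection of finite trace in $B$. Remove from it a
maximal orthogonal family of nonzero subprojections which are not
$\delta$-norming. By subadditivity the remainder $g_\delta$ is nonzero.
Every nonzero subprojection of $g_\delta$ in $B$ is $\delta$-norming.

In the $\mathrm{II}_1$ case, let $h$ be the trace. Choose $m$ with
$n/m\le\tau_B(g_{1/n^2})$. By property $\Gamma$ and \cite{Dixmier}, there
are partitions of unity into $m$ projections of trace $1/m$ which commute
as nearly as we wish with a given finite set. These partitions give (1) and
(2).

Now let $M$ be of type $\mathrm{III}_\lambda$, $\lambda<1$. We claim:
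\begin{equation}\label{eq:claim}
 \begin{gathered}
 \text{if $0\ne\varphi\in L_1(B)_+$ and $\varepsilon>0$, then $\varphi z$
 is $\varepsilon$-norming}\\
 \text{for some projection $z\in Z(B)$.}
 \end{gathered}
\end{equation}
First let $\varphi=f$ be a projection, with central support $c$. There are
$l\ge0$ and a central projection $0\ne z\le c$ with
$\theta^l(fz)\precsim g_{\varepsilon/2}$. Otherwise the comparison theorem
gives $g_{\varepsilon/2}\theta^l(c)\precsim\theta^l(f)$ for every $l$, and
so
\[
 \sum_{l\ge0}\tau_B(g_{\varepsilon/2}\theta^l(c))
 \le\sum_{l\ge0}\lambda_0^l\tau_B(f)<\infty .
\]
This is impossible, since $\sum_l\theta^l(c)=\infty$ almost everywhere by
recurrence. In $L_1(M)$ we have $u^l(fz)u^{-l}=\beta\,\theta^l(fz)$, where
$\beta$ is positive, nonsingular and affiliated with $Z(B)$. Shrink $z$ so
that $\beta$ is nearly constant on $\theta^l(z)$. Then $fz$ is
$\varepsilon$-norming.

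Next let $\varphi=\sum_{j\le m}\rho_jf_j$, with $\rho_j>0$ and with
orthogonal, mutually equivalent projections $f_j$. By
Lemma~\ref{lem:triangle}, applied in $N^\U$, there is $\delta>0$ such that
any $y_1,\dots,y_m$ in the unit ball of $L_p(N)$ with
$\|\sum y_j\|_p^p>(1-\delta)m$ satisfy
$\|\sum\rho_j^{1/p}y_j\|_p^p>(1-\varepsilon)\sum\rho_j$. Hence $\varphi z$
is $\varepsilon$-norming whenever $(\sum f_j)z$ is $\delta$-norming, and
the first case applies.

Central direct sums of elements of this form are dense in $L_1(B)_+$,
because $B$ is of type II. Given a general $\varphi$ and $0<\delta<1$,
choose such a sum $\varphi'$ with
$\|\varphi-\varphi'\|_1<\delta\|\varphi\|_1$. The Hahn decomposition gives
a nonzero central projection $z_1$, lying in one summand, such that
$\|(\varphi-\varphi')z\|_1<\delta\|\varphi z\|_1$ for all central
$0\ne z\le z_1$. Apply the second case to $\varphi'z_1$ and
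$\varepsilon/2$. For small $\delta$, uniform continuity of $F$ proves
\eqref{eq:claim}.

Let $h\in L_1(B)$ be a faithful state. If $\lambda>0$, then $z=1$ in
\eqref{eq:claim}, and the trivial partition works. Let $\lambda=0$. The
orbit relation of $\theta$ on the spectrum of $Z(B)$ is, almost everywhere,
an increasing union of finite subrelations $\mathcal R_n$. Let $M_n$ be
generated by $B$ and the partial isometries $u^lz$, $z\in Z(B)$, whose
graphs lie in $\mathcal R_n$. The union of the $M_n$ is strongly dense in
$M$.

Fix $n$, and let $z_0$ be the indicator of a transversal of
$\mathcal R_n$. Choose partial isometries $u_j\in M_n$ of the above form
with $\sum_ju_j^*u_j=1$ and $u_ju_j^*\le z_0$. Choose isometries
$v_{jm}\in B$, $m\le n$, with orthogonal ranges, and put
\[
 \varphi=\sum_{j,m}v_{jm}u_jhu_j^*v_{jm}^*\in L_1(B)_+ .
\]
Its central support is $z_0$. For a central projection $z\le z_0$ with
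$\mathcal R_n$-saturation $\bar z$, the element $\varphi z$ is equivalent
to $h\bar z\otimes1_{\MM_n}$. By \eqref{eq:claim} and exhaustion,
$z_0=\sum_iz_i$ with each $\varphi z_i$ being $n^{-2}$-norming. Put
$q_{n,i}=\bar z_i$. The map in (1) is an $h$-preserving conditional
expectation whose range contains $M_n$, so (1) holds.
\end{proof}

\subsection{A unitary average}

Fix $h$ and $q_{n,i}$ as in Lemma~\ref{lem:norming}. Let $\mathcal A$ be
the algebra of entire elements of $M$ for the modular group of $h$. Choose
contractive rows $v_{n,i}$ and columns $w_{n,i}$ witnessing (2). For every
projection $r\in\MM_n$, the $p$-triangle inequality gives
\begin{equation}\label{eq:proj}
 \bigl\|T\bigl(v_{n,i}(h^{1/p}q_{n,i}\otimes r)w_{n,i}\bigr)\bigr\|_p^p
 \ge(\Tr r-1/n)\,h(q_{n,i}).
\end{equation}

Let $k=\lfloor\sqrt n\rfloor$. For $u\in U(n)$, let $v$ consist of the
first $k$ entries of $v_{n,i}u$, and $w$ of the first $k$ entries of
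$u^*w_{n,i}$. Define a contractive row and a contractive column, indexed by
$0,\dots,k$, by
\[
 V_{n,i}(u)=\bigl((1-vv^*)^{1/2},\ v\bigr),\qquad
 W_{n,i}(u)=\begin{pmatrix}(1-w^*w)^{1/2}\\ w\end{pmatrix}.
\]
Equip $\Omega=\prod_nU(n)$ with Haar measure and coordinates $u_n$. Put
\[
 N_1=L_\infty(\Omega)\ot N,\qquad A=\ell_\infty\ot N_1,\qquad \Q=A^\U .
\]
Let $X=[x_{ml}]_{m,l\ge0}$ be a finitely supported matrix over
$\mathcal Ah^{1/p}$. For large $n$, define
\[
 \Theta_n(X)=\Bigl(T\bigl(V_{n,i}(u_n)\,[q_{n,i}x_{ml}q_{n,i}]\,
                  W_{n,i}(u_n)\bigr)\Bigr)_i\in L_p(A).
\]
Then $\|\Theta_n(X)\|_p\le\|[\sum_iq_{n,i}x_{ml}q_{n,i}]\|_p$, which tends
to $\|X\|_p$ by Lemma~\ref{lem:norming}(1). Thus $\Theta=(\Theta_n)_\U$
extends to a contraction from the finitely supported matrices over $L_p(M)$
to $L_p(\Q)$. Write
\[
 z_{ml}(x)=\Theta(x\otimes e_{ml})\qquad(x\in L_p(M),\ m,l\ge0).
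\]

Let $g$ be a finitely supported permutation of $\{0,1,2,\dots\}$ fixing
$0$. Right translation of $u_n$ by the corresponding permutation matrix
induces an automorphism of $\Q$ which sends $z_{ml}(x)$ to
$z_{g(m)g(l)}(x)$. This defines a group action.

The map $(y_i)_i\mapsto\sum_iy_i$ is a contraction from $L_p(A)$ to
$L_p(N_1)$. Let $\Sigma$ be its ultrapower. The mean of $vv^*$ over $U(n)$
is at most $k/n$, and $(1-(1-vv^*)^{1/2})^2\le vv^*$. The same holds for
$w^*w$. By \eqref{eq:state}, the zeroth entries of $V_{n,i}$ and $W_{n,i}$
may therefore be replaced by $1$ in the limit.
Lemma~\ref{lem:norming}(1) now gives
\begin{equation}\label{eq:recover}
 \Sigma z_{00}(x)=Tx\qquad(x\in L_p(M)).
\end{equation}

For $j=1,2,3,4$, let $G_j$ be the group of finitely supported permutations
of $I_j=\{j,j+4,j+8,\dots\}$. Let $P_j\in\Q$ be the join of the supports of
the $G_j$-fixed elements of $L_1(\Q)_+$. By taking powers, we may use any
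$L_q(\Q)_+$ here. In particular,
\begin{equation}\label{eq:fixed}
 y=P_jyP_j\qquad\text{if $y\in L_p(\Q)$ is fixed by $G_j$.}
\end{equation}
The projections $P_j$ are fixed by all four groups. If $q$ is a $G_j$-fixed
projection and $\varphi\ge0$ is $G_j$-fixed, then so is $q\varphi q$. Hence
$q$ commutes with $P_j$, and the $P_j$ commute with one another.

\begin{lemma}\label{lem:blocks}
Let $i,j\in\{0,\dots,4\}$ be distinct.

\textup{(a)} If $0\ne m\in\{i,j\}$, then $(1-P_m)z_{ij}(x)(1-P_m)=0$ for
all $x\in L_p(M)$.

\textup{(b)} If $i,j\ge1$, then $z_{ij}(h^{1/p})$ has norm one and is
annihilated on both sides by $P_iP_j$.
\end{lemma}

\begin{proof}
(a) We treat $m=j$; the other case is symmetric. For $l\in I_j$, put
$y_l=(1-P_j)z_{il}(x)(1-P_j)$ and $\zeta_l=|y_l|^{p/2}\in L_2(\Q)$. The
group $G_j$ permutes these vectors, so $\tr(\zeta_l\zeta_{l'})$ has a
constant value $c$ for $l\ne l'$. Their Ces\`aro means therefore converge
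to a $G_j$-fixed vector $\zeta\ge0$ with $\|\zeta\|_2^2=c$. Since $\zeta$
is supported under $1-P_j$, we have $c=0$. Thus the right supports of the
$y_l$ are orthogonal. The same holds for their left supports. A sum of $m'$
of them consequently has norm $(m')^{1/p}\|y_j\|_p$. By contractivity of
$\Theta$, this norm is at most $(m')^{1/2}\|x\|_p$. Hence $y_j=0$.

(b) By \eqref{eq:proj}, $\|\Theta(h^{1/p}\otimes r)\|_p^p=\Tr r$ for every
projection $r$ supported on finitely many positive indices. By
Lemma~\ref{lem:triangle}, orthogonal projections have disjoint images. Let
$v=\sum_{l<m}e_{i+4l,j+4l}$. Then $v+v^*$ is the difference of two
orthogonal projections of rank $m$, so
$\|\Theta(h^{1/p}\otimes(v+v^*))\|_p^p=2m$. This is equality in the
$p$-triangle inequality for $2m$ terms of norm at most one. Hence the
elements $z_{i+4l,j+4l}(h^{1/p})$, $l\ge0$, have norm one and are pairwise
disjoint. They lie in one orbit of $G_i\times G_j$. Every positive normal
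functional fixed by this group therefore vanishes on their supports.

It remains to show that the join $e'$ of the supports of these functionals
is $P_iP_j$. Put $q=P_iP_j-e'$, and let $\zeta\in L_2(\Q)_+$ be
$G_j$-fixed. The orthogonal projection of $q\zeta q$ onto the $G_i$-fixed
vectors lies in the closed convex hull of its $G_i$-orbit. It is positive,
fixed by both groups and supported under $q$, so it is zero. Thus
$q\zeta q$ is supported under $1-P_i$, and hence vanishes. As $\zeta$ is
arbitrary, $q=qP_j=0$.
\end{proof}

\subsection{The second variation}

The following lemma says that a Schur complement vanishes at a norming
vector.

\begin{lemma}\label{lem:second}
Let $e\in\Q$ be a projection and $f=1-e$. Let $H,Y,D\in L_p(\Q)$ satisfy
$H=fHf$, $\|H\|_p=1$, $fYf=0$, $D=eDe$ and
\[
 \|H+tY+t^2D\|_p\le1+Kt^2/2\qquad(t>0).
\]
Let $H=u\omega^{1/p}$ be the polar decomposition. Then $eYe=0$, and there
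are unique $\alpha\in L_2(\Q)s(\omega)$ and $\beta\in s(\omega)L_2(\Q)$
with $eYf=\alpha\omega^\gamma$ and $fYe=u\omega^\gamma\beta$. They satisfy
\[
 D=\alpha\,\omega^\kappa\beta,\qquad \|\alpha\|_2^2+\|\beta\|_2^2\le K .
\]
\end{lemma}

\begin{proof}
Let $Z_t=H+tY+t^2D=u_t\omega_t^{1/p}$ be the polar decomposition. Put
$\alpha_t=u_t\omega_t^{1/2}$, $\beta_t=\omega_t^{1/2}$ and
$m=\|Z_t\|_p^p$. Then $Z_t=\alpha_t\omega_t^\kappa\beta_t$ and
$1\le m\le1+pKt^2/2$. Since $H=fZ_tf$,
\[
 1\le m^\kappa\|f\alpha_t\|_2\|\beta_tf\|_2
 \le m^\kappa\bigl(m-\tfrac12\|e\alpha_t\|_2^2-\tfrac12\|\beta_te\|_2^2\bigr).
\]
Consequently,
\[
 \|e\alpha_t\|_2^2+\|\beta_te\|_2^2\le2(m-m^{-\kappa})
 \le\tfrac2p(m-1)\le Kt^2 .
\]
Thus $\|eZ_te\|_p=O(t^2)$, which gives $eYe=0$.

As $t\to0$, continuity of the Mazur maps gives $\omega_t\to\omega$,
$\alpha_t\to u\omega^{1/2}$ and $\beta_t\to\omega^{1/2}$. Identify $\Q$
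with its expected copy in $\Q^\U$. In $L_2(\Q^\U)$, define
\[
 \alpha=(n\,e\alpha_{1/n})_\U\,s(\omega),\qquad
 \beta=s(\omega)\,(n\,\beta_{1/n}e)_\U .
\]
The three identities follow by taking the corners of $Z_{1/n}$. For
$\varepsilon>0$, the operator
$\alpha1_{(\varepsilon,\infty)}(\omega)
=eYf\,\omega^{-\gamma}1_{(\varepsilon,\infty)}(\omega)$ is affiliated with
the core of $\Q$. By \eqref{eq:dist}, it tends to $\alpha$ in measure as
$\varepsilon\to0$. Hence $\alpha\in L_2(\Q)$, and likewise
$\beta\in L_2(\Q)$. Uniqueness follows from the support conditions.
\end{proof}

\begin{proposition}\label{prop:factor}
Let $B=\Q\oplus\Q^{\op}$. There are a state $\omega\in L_1(B)$ and linear
contractions
\[
 V_0,V_3:L_2(M)\to L_2(B)s(\omega),\qquad
 W_0,W_4:L_2(M)\to s(\omega)L_2(B)
\]
with the following properties, for $i\in\{0,3\}$, $j\in\{0,4\}$ and
$\xi,\eta\in L_2(M)$.
\begin{enumerate}
\item The two components of $(V_i\xi)\,\omega^\kappa(W_j\eta)$ have sum
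$z_{ij}(\xi h^\kappa\eta)$.
\item The element $(V_i\xi)\,\omega^\kappa(W_4\eta)$ depends only on $i$
and the product $\xi h^\kappa\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $e=P_1P_2$, $f=1-e$, $f_1=(1-P_1)P_2$ and $f_2=P_1(1-P_2)$. Let
$H=z_{12}(h^{1/p})=u\psi^{1/p}$ be the polar decomposition. By
Lemma~\ref{lem:blocks},
\[
 \|H\|_p=1,\qquad H=f_1Hf_2+f_2Hf_1 .
\]
Thus $\psi$ commutes with $f_1$ and $f_2$, $\psi=f_1\psi+f_2\psi$,
$f_1u=uf_2$ and $f_2u=uf_1$.

Consider the matrix
\[
 X_t=h^{1/p}\otimes e_{12}
   +t\bigl(\xi h^\gamma\otimes e_{i2}+h^\gamma\eta\otimes e_{1j}\bigr)
   +t^2\,\xi h^\kappa\eta\otimes e_{ij}.
\]
It is the product of a column with entries $h^{1/2},t\xi$, the element
$h^\kappa$, and a row with entries $h^{1/2},t\eta$. Hence
$\|X_t\|_p\le1+t^2(\|\xi\|_2^2+\|\eta\|_2^2)/2$. By \eqref{eq:fixed}, the
values of $z_{i2}$, $z_{1j}$ and $z_{ij}$ are supported under $P_1$, $P_2$
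and $e$, respectively. Since $fP_1=f_2$ and $fP_2=f_1$,
Lemma~\ref{lem:blocks}(a) gives $fz_{i2}f=fz_{1j}f=0$. So
Lemma~\ref{lem:second} applies to $\Theta(X_t)$.

Taking first $\eta=0$ and then $\xi=0$, we obtain linear maps determined by
\[
\begin{aligned}
 ez_{i2}(\xi h^\gamma)f&=\alpha_i(\xi)\psi^\gamma,&\qquad
 fz_{i2}(\xi h^\gamma)e&=u\psi^\gamma\beta_i'(\xi),\\
 ez_{1j}(h^\gamma\eta)f&=\alpha_j'(\eta)\psi^\gamma,&
 fz_{1j}(h^\gamma\eta)e&=u\psi^\gamma\beta_j(\eta).
\end{aligned}
\]
They satisfy $\alpha_i=\alpha_if_2$, $\beta_j=f_2\beta_j$,
$\alpha_j'=\alpha_j'f_1$ and $\beta_i'=f_1\beta_i'$. For general
$\xi,\eta$, Lemma~\ref{lem:second} now yields
\begin{equation}\label{eq:schur}
 z_{ij}(\xi h^\kappa\eta)
 =\alpha_i(\xi)(f_2\psi)^\kappa\beta_j(\eta)
 +\alpha_j'(\eta)(f_1\psi)^\kappa\beta_i'(\xi).
\end{equation}
Put $\omega=f_2\psi\oplus f_1\psi$, $V_i=\alpha_i\oplus\beta_i'$ and
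$W_j=\beta_j\oplus\alpha_j'$. These maps are contractions by
Lemma~\ref{lem:second}, and \eqref{eq:schur} is (1).

For (2), apply Lemma~\ref{lem:second} in the same way to
$z_{34}(h^{1/p})+tz_{14}(\xi h^\gamma)$, with the projection $P_3P_4$. Its
first conclusion and \eqref{eq:fixed} give $P_4z_{14}(x)P_4=0$ for
$x=\xi h^\gamma$, hence for all $x$ by density. As $H=P_4HP_4$,
\[
 u\psi^\gamma\beta_4(\eta)P_4=fP_4z_{14}(h^\gamma\eta)P_4e=0 .
\]
Thus $\beta_4(\eta)P_4=0$. On the other hand,
$\beta_i'(\xi)P_4=\beta_i'(\xi)$, because $G_4$ fixes $z_{i2}$. For $j=4$,
the two terms of \eqref{eq:schur} are therefore
$z_{i4}(\xi h^\kappa\eta)(1-P_4)$ and $z_{i4}(\xi h^\kappa\eta)P_4$.
\end{proof}

\subsection{Construction of the homomorphisms}

\begin{lemma}\label{lem:hom}
Let $\omega$ be a faithful normal state on a von Neumann algebra $B$. Let
$V,W:L_2(M)\to L_2(B)$ be contractions with
$Vh^{1/2}=Wh^{1/2}=\omega^{1/2}$. Suppose that
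$(V\xi)\,\omega^\kappa(W\eta)$ depends only on $\xi h^\kappa\eta$. Then
there is a unital expected homomorphism $\pi:M\to B$ with $\pi(h)=\omega$
which induces both $V$ and $W$.
\end{lemma}

\begin{proof}
Let $\Delta$ and $\Delta_\omega$ be the modular operators of $h$ and
$\omega$, so that $\Delta^z\xi=h^z\xi h^{-z}$ on $\mathcal Ah^{1/2}$. For
$t>0$ and $\zeta,\zeta'\in L_2(B)$,
\begin{equation}\label{eq:modular}
 \zeta\omega^t=\omega^t\zeta'\quad\Longleftrightarrow\quad
 \zeta\in\operatorname{dom}\Delta_\omega^{-t}\text{ and }
 \zeta'=\Delta_\omega^{-t}\zeta .
\end{equation}
Indeed, the left side defines a closed operator which agrees with
$\Delta_\omega^{-t}$ on the usual core of entire vectors. It commutes with
the modular unitaries, hence with the spectral projections of
$\Delta_\omega$. The two operators therefore coincide.

Let $\xi,\eta\in\mathcal Ah^{1/2}$. Since
$\xi h^\gamma=h^\gamma\Delta^{-\gamma}\xi$, the hypothesis gives
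$(V\xi)\omega^\gamma=\omega^\gamma W\Delta^{-\gamma}\xi$. By
\eqref{eq:modular}, $\Delta_\omega^{-\gamma}V\xi=W\Delta^{-\gamma}\xi$. The
three lines theorem shows that
\[
 U(z)=\Delta_\omega^{-z}V\Delta^z\qquad(0\le\operatorname{Re}z\le\gamma)
\]
defines a weakly continuous family of contractions, holomorphic in the open
strip, with $U(0)=V$ and $U(\gamma)=W$. Because $p<1$, the point $1/2$ lies
in the open strip. Put $U=U(1/2)$.

We have $\xi\eta h^\kappa=\xi h^\kappa\Delta^{-\kappa}\eta$. By
\eqref{eq:modular},
$\omega^\kappa W\Delta^{-\kappa}\eta
=\omega^\kappa\Delta_\omega^{-\kappa}U\eta=(U\eta)\omega^\kappa$. Thus
$(V\xi)(U\eta)$ depends only on $\xi\eta$. Write $\xi\eta=xh$ with
$x\in\mathcal A$. Since $V$ is a contraction and $Vh^{1/2}=\omega^{1/2}$,
we have $V^*\omega^{1/2}=h^{1/2}$. Therefore
\[
 \tr\bigl((V\xi)(U\eta)\bigr)=\tr\bigl(V(xh^{1/2})\,\omega^{1/2}\bigr)
 =\tr(xh)=\tr(\xi\eta).
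\]
For $\eta=\xi^*$ this is equality in the Cauchy--Schwarz inequality. Hence
$U$ is an isometry and $U(\xi^*)=(V\xi)^*$. The function
$z\mapsto\langle U(z)\eta,U\eta\rangle$ attains its maximum modulus at
$1/2$, so it is constant. It follows that $U(z)=U$ for all $z$. In
particular, $V=W$, and this map preserves adjoints and intertwines the
modular groups.

By continuity and Kaplansky's density theorem,
$V(\xi x)V(\eta)=V(\xi)V(x\eta)$ for all $\xi,\eta\in L_2(M)$ and $x\in M$.
Hence
\begin{equation}\label{eq:mult}
 V(xh^{1/2})^*V(yh^{1/2})=\omega^{1/2}V(x^*yh^{1/2})\qquad(x,y\in M).
\end{equation}
For a contraction $x$, add the diagonal cases of \eqref{eq:mult} for $x$
and $(1-x^*x)^{1/2}$. This gives $|V(xh^{1/2})|^2\le\omega$. Thus
$V(xh^{1/2})=\pi(x)\omega^{1/2}$ for a unique $\pi(x)\in B$. By
\eqref{eq:mult}, $\pi(x)^*\pi(y)=\pi(x^*y)$, so $\pi$ is a unital
$*$-homomorphism. It is normal because $\omega\circ\pi=h$. Its range is
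invariant under the modular group of $\omega$. Takesaki's theorem
\cite[Theorem~IX.4.2]{Takesaki} provides an $\omega$-preserving conditional
expectation onto this range.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
We use the notation of Proposition~\ref{prop:factor}. By (1) there,
Lemma~\ref{lem:blocks}(b) and the $p$-triangle inequality,
$\|(V_3h^{1/2})\,\omega^\kappa(W_4h^{1/2})\|_p\ge1$.
Lemma~\ref{lem:holder} gives partial isometries $v,w$ with
\[
 V_3h^{1/2}=v\omega^{1/2},\qquad W_4h^{1/2}=\omega^{1/2}w,\qquad
 v^*v=ww^*=s(\omega).
\]
Apply Lemma~\ref{lem:hom} to $v^*V_3(\cdot)$ and $W_4(\cdot)w^*$ in
$s(\omega)Bs(\omega)$. We obtain an expected homomorphism $\pi:M\to B$ with
$\pi(h)=\omega$ and $(W_4\eta_1)w^*=\pi(\eta_1)$ for $\eta_1\in L_2(M)$.

By Proposition~\ref{prop:factor}(2), the element
$(V_0\xi_1)\pi(h^\kappa\eta_1)$ depends only on $\xi_1h^\kappa\eta_1$. For
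$x\in\mathcal A$ it follows that
$V_0(\xi_1x)\omega^\gamma=(V_0\xi_1)\pi(x)\omega^\gamma$, and hence
$V_0(\xi_1x)=(V_0\xi_1)\pi(x)$. By Proposition~\ref{prop:factor}(1), the
components of $(V_0\xi_1)\pi(y)(W_0\eta_1)$ have sum
$z_{00}(\xi_1y\eta_1)$ when $y=xh^\kappa$. By density this holds for all
$y\in L_{1/\kappa}(M)$. The components of $\pi$ are an expected
homomorphism $\pi_1$ and an expected antihomomorphism $\pi_2$ into $\Q$.
For fixed $\xi_1,\eta_1\in L_2(M)$, we thus have
$\alpha,\beta,\alpha',\beta'\in L_2(\Q)$ with
\begin{equation}\label{eq:z00}
 z_{00}(\xi_1y\eta_1)=\alpha\,\pi_1(y)\,\beta+\alpha'\pi_2(y)\,\beta'
 \qquad(y\in L_{1/\kappa}(M)).
\end{equation}

Regard $A$ as the diagonal of $A_1=B(\ell_2)\ot N_1$, and $N_1$ as the
upper left corner. For $\alpha,\beta\in L_2(A)$, put
$\widehat\alpha=\sum_ie_{1i}\otimes\alpha_i$ and
$\check\beta=\sum_ie_{i1}\otimes\beta_i$. These maps are isometric on
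$L_2$, and $\sum_i\alpha_iy_i\beta_i=\widehat\alpha\,y\,\check\beta$ for
$y\in L_{1/\kappa}(A)$. This identity passes to the ultrapowers. Factor
$\xi=\xi_1\xi_2$ and $\eta=\eta_2\eta_1$ with $\xi_1,\eta_1\in L_2(M)$ and
$\xi_2,\eta_2\in L_{2/\kappa}(M)$. Take $y=\xi_2x\eta_2$ in \eqref{eq:z00}
and apply $\Sigma$. By \eqref{eq:recover} and
Subsection~\ref{sec:notation}, $T(\xi x\eta)$ has the required form, with
$\pi_1,\pi_2$ now mapping into $A_1^\U$.

Finally, let $q$ be the unit of the expected copy of $N$ in $A_1^\U$, and
put $\cP=qA_1^\U q$. We may compress the formula by $q$ and cut each
$\pi_i$ by the central support of $q$. Then $\pi_i(1)\precsim q$, because
$\pi_i(1)$ is $\sigma$-finite and $q$ is properly infinite. Conjugation by
partial isometries moves both coefficients into $\cP$.
\end{proof}

\section{The proof of Theorem~\ref{thm:rep}}\label{sec:descent}

Replacing $N$ by $N\ot B(\ell_2)$, we see that Theorem~\ref{thm:rep}
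follows from Theorem~\ref{thm:key} and the next proposition. The
expectation onto $N$ does not act on $L_p$, so we use uniqueness in its
place.

\begin{proposition}
Let $M$ be admissible, and let $N$ be properly infinite with separable
predual. Suppose that $t=t_1+t_2$ maps $M$ into $L_p(N)$, where $t_1$ and
$t_2$ are coefficients of an expected homomorphism and of an expected
antihomomorphism into an extension of $N$. Then $t_1$ and $t_2$ are such
coefficients with respect to $N$ itself.
\end{proposition}

\begin{proof}
Given extensions $\cP_n$ of $N$, let $\cP$ be their free product with
amalgamation over $N$; see~\cite{Ueda}. It is an extension of $N$, with
expectation $E_N$. It has compatible faithful normal expectations $E_n$
onto $\cP_n$, and $E_nE_m=E_N$ for $n\ne m$. We have:
\begin{equation}\label{eq:free}
 \text{if $y_n\in L_p(\cP_n)$ and $y_n\to y$ in $L_p(\cP)$, then
 $y\in L_p(N)$.}
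\end{equation}
Indeed, the Mazur map reduces this to the corresponding statement in $L_1$.
There, $E_Ny_n-y_{n+1}=E_{n+1}(y_n-y_{n+1})\to0$.

First let all $\cP_n$ be copies of the given extension. The corresponding
copies of $t_1,t_2$ satisfy
$t_1^{(n)}-t_1^{(m)}=t_2^{(m)}-t_2^{(n)}$. Both sides vanish by
Lemma~\ref{lem:anti}. By \eqref{eq:free}, $t_1$ and $t_2$ take values in
$L_p(N)$. It now suffices to treat $t_1\ne0$, since the same argument
applies to $M^{\op}$ and $t_2$.

Consider all realizations $t_1=a\pi(\cdot)b$, where $\pi$ is any
homomorphism into any extension of $N$. Rescale $t_1$ so that the infimum
of $\|a\|_{2p}\|b\|_{2p}$ is $1$. Choose realizations
$(\pi_n,a_n,b_n)$ in extensions $\cP_n$ with
$\|a_n\|_{2p}=\|b_n\|_{2p}\to1$. Apply Lemma~\ref{lem:two}(b) in their free
product to the $n$th and $m$th realizations. Minimality gives
$\|c_1c_2^*\|_p\|d_1^*d_2\|_p\ge1$. By H\"older's inequality, both factors
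tend to $1$ as $n,m\to\infty$. The last assertion of
Lemma~\ref{lem:holder}, applied in an ultrapower, shows that
$\|c_1-c_2\|_{2p}\to0$ and $\|d_1-d_2\|_{2p}\to0$. Hence the completely
positive maps
\[
 \Psi_n(x)=\begin{pmatrix}a_n\pi_n(x)a_n^*&t_1(x)\\
                t_1(x^*)^*&b_n^*\pi_n(x)b_n\end{pmatrix}
\]
converge uniformly on the unit ball of $M$. By \eqref{eq:free}, their limit
$\Psi$ takes values in $L_p(\MM_2(N))$.

Put $d=\Psi(1)$. Then $\Psi(x)=d^{1/2}\Phi(x)d^{1/2}$ for a unique
completely positive map $\Phi:M\to s(d)\MM_2(N)s(d)$. If $x_i\downarrow0$,
uniform convergence gives $\Psi(x_i)\to0$, so $\Phi(x_i)\downarrow0$. Thus
$\Phi$ is normal. By \cite[Theorem~2.3]{HM}, a normal completely positive
map into a properly infinite algebra, with all preduals separable, has the
form $v^*\rho(\cdot)v$ with $v$ and the homomorphism $\rho$ in that
algebra. Taking the $(1,2)$-entry, we obtain $t_1=a\rho(\cdot)b$ with
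$\rho:M\to N$ and $a,b\in L_{2p}(N)$.

Let $z$ be the sum of a maximal orthogonal family of nonzero projections
$z_i\le\rho(1)$ in $\rho(M)'\cap N$ such that $\rho(\cdot)z_i$ is expected.
Then $\rho(\cdot)z$ is expected. The map
\[
 t'=a\rho(\cdot)(1-z)b=t_1-a\rho(\cdot)zb
\]
is therefore also a coefficient of an expected homomorphism $\pi'$ into the
original extension. Let $E'$ be its left inverse, as in \eqref{eq:bimod}.
If $t'\ne0$, Lemma~\ref{lem:two}(a) gives $0\ne v=(1-z)v\pi'(1)$ with
$\rho(x)v=v\pi'(x)$. Then $y\mapsto E'(v^*yv)$ is a nonzero normal positive
$\rho$-bimodular map from $N$ to $M$. Its support is orthogonal to $z$,
which contradicts maximality. Hence $t_1=a\rho(\cdot)zb$.
\end{proof}

\section{The proofs of Theorems~\ref{thm:III} and~\ref{thm:II}}
\label{sec:index}

We recall the facts on finite index that we use~\cite{BDH,Kosaki,PP}. Let
$M\subset N$ be factors with an expectation $E$ of finite index. There is a
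finite row $v$ over $N$ such that $y=vE(v^*y)$ for all $y\in N$. The basic
construction embeds $N$ with finite index in a corner of some $\MM_k(M)$.
In particular, $N$ is finite if $M$ is finite.

\subsection{From a complemented embedding to finite index}

The passage from a factorization of the identity to an intertwiner follows
the scheme of \cite[Section~2]{HM}. The bound on the index comes from the
expectation supplied by Theorem~\ref{thm:rep}.

\begin{proposition}\label{prop:necessary}
Let $M,N$ be admissible, and put $\cN=N\ot B(\ell_2)$. Suppose that
$L_p(M)$ is isomorphic to a complemented subspace of $L_p(N)^n$. Then $M$
or $M^{\op}$ is isomorphic to a finite index subfactor of $q\cN q$ for some
nonzero projection $q\in\cN$.
\end{proposition}

\begin{proof}
Write the identity of $L_p(M)$ as $\sum_{k\le n}S_kT_k$, with bounded maps
$T_k:L_p(M)\to L_p(N)$ and $S_k:L_p(N)\to L_p(M)$. Fix a faithful normal
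state $h$ on $M$. By Theorem~\ref{thm:rep}, $T_k(h^{1/2p}xh^{1/2p})$ is a
sum of two terms $a\pi(x)b$, where we may assume that $a=e_{11}a$ and
$b=be_{11}$. Take polar decompositions $a=|a^*|\alpha$ and $b=\beta|b|$.
Then $|a^*|,|b|\in L_{2p}(N)$ and $\alpha\pi(x)\beta\in N$.

Apply Theorem~\ref{thm:rep} to $S_k$, $|a^*|$ and $|b|$. Tensor the
resulting homomorphism with the identity of $B(\ell_2)$, and the
antihomomorphism with the transposition. We obtain expected maps $\rho$
from $\cN$ to $\mathcal M=M\ot B(\ell_2\otimes\ell_2)$, and
$S_k(a\pi(x)b)$ is a sum of coefficients of the compositions $\rho\pi$.

Identify $M$ with the upper left corner of $\mathcal M$. We have written
$x\mapsto h^{1/2p}xh^{1/2p}$ as a finite sum of coefficients of expected
homomorphisms and antihomomorphisms of the form $\rho\pi$. By
Lemma~\ref{lem:anti}, the antihomomorphic terms have sum zero. By
Lemma~\ref{lem:two}(a), one of the remaining terms admits an intertwiner
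\[
 0\ne v\in\rho\pi(1)\,\mathcal M\,1_M,\qquad \rho\pi(x)v=vx\quad(x\in M).
\]
Here $\pi$ and $\rho$ are both homomorphisms or both antihomomorphisms. In
the second case replace $\cN$ by $\cN^{\op}$. Since $M$ is a factor, we may
assume that $v^*v=1_M$.

The map $\psi(y)=v^*\rho(y)v$ from $\cN$ to $M$ is normal, positive and
$\pi$-bimodular. Let $E$ be the left inverse of $\rho$, and put
$\lambda=E(vv^*)$. Then $0\ne\lambda\le\pi(1)$, and $\lambda$ commutes with
$\pi(M)$. Choose $\delta>0$ with $q=1_{[\delta,\infty)}(\lambda)\ne0$. For
$y\in(q\cN q)_+$,
\[
 \|\psi(y)\|=\|\rho(y^{1/2})vv^*\rho(y^{1/2})\|
 \ge\|y^{1/2}\lambda y^{1/2}\|\ge\delta\|y\| .
\]
In particular, $\psi(q)$ is a scalar in $(0,1]$. Thus
$E_0(y)=\psi(q)^{-1}\pi(\psi(y))q$ is a normal conditional expectation from
$q\cN q$ onto $\pi(M)q$, and $\|E_0(y)\|\ge\delta\|y\|$ for $y\ge0$. Apply
this inequality to $c^{-1/2}yc^{-1/2}$, where $c=E_0(y)+\varepsilon q$. We
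obtain $\delta y\le E_0(y)+\varepsilon q$ for every $\varepsilon>0$. Hence
$E_0$ has finite index.
\end{proof}

\subsection{Completion of the proofs}

The use of Hansen's inequality in the next lemma is taken from
\cite[Lemma~2.2]{HS}.

\begin{lemma}\label{lem:sufficient}
If $M\subset N$ is a finite index inclusion of factors with separable
preduals, then $L_p(M)$ is complemented in $L_p(N)$.
\end{lemma}

\begin{proof}
Let $E$ and $v$ be as at the beginning of this section. Let
$h\in L_1(M)\subset L_1(N)$ be a faithful state. For $y\in N$, consider the
column $x=E(v^*y)h^{1/p}$ over $L_p(M)$. Then
\[
 vx=yh^{1/p},\qquad E(v^*v)x=x,\qquad E(v)x=E(y)h^{1/p}.
\]
Hansen's inequality~\cite{Hansen}, extended to measurable operators by
truncation, gives $(v|x^*|^2v^*)^{p/2}\ge\|v\|^{p-2}v|x^*|^pv^*$. Hence
\[
 \|yh^{1/p}\|_p^p\ge\|v\|^{p-2}\tr\bigl(|x^*|^pE(v^*v)\bigr)
 =\|v\|^{p-2}\|x\|_p^p .
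\]
Thus $yh^{1/p}\mapsto E(y)h^{1/p}$ extends to a bounded projection from
$L_p(N)$ onto $L_p(M)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:III} and~\ref{thm:II}]
In Proposition~\ref{prop:necessary}, we have $q\cN q\cong N$ in the type
III case. In the $\mathrm{II}_1$ case $q$ is finite, so $q\cN q$ is an
amplification $N^t$. This proves that the finite index conditions are
necessary.

Conversely, $L_p(M^{\op})$ is isometric to $L_p(M)$, and $L_p(N^t)$ is a
corner of $L_p(\MM_k(N))\approx L_p(N)^{k^2}$ for $k\ge t$. So
Lemma~\ref{lem:sufficient} gives the required complemented embeddings.

It remains to obtain an isomorphism when both factors are of type III or
both are McDuff. By the basic construction, the finite index condition is
symmetric. Hence each of $X=L_p(M)$ and $Y=L_p(N)$ is complemented in a
finite power of the other. Since $M\cong\MM_2(M)\cong\MM_3(M)$, we have
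$X\approx X^4\approx X^9$. The first relation gives $X^9\approx X^3$. Thus
$X\approx X^3$ and $X^2\approx X^4\approx X$. Likewise $Y^2\approx Y$.
Writing $Y\approx X\oplus Z$, we get $Y\approx X\oplus X\oplus Z\approx
X\oplus Y$, as in Pe\l czy\'nski's decomposition method. By symmetry,
$X\approx X\oplus Y\approx Y$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:III} fails for every $p\ge1$. Let $Q$ be any
$\mathrm{II}_1$ factor with separable predual, and let $R_\lambda$,
$0<\lambda<1$, be the Powers factors. These embed in one another with
expectation~\cite{HRS}. The decomposition method then shows that all the
spaces $L_p(Q\ot R_\lambda)$ are isomorphic when $p\ge1$. For $p<1$, an
isomorphism $L_p(Q\ot R_\lambda)\approx L_p(Q\ot R_\mu)$ forces
$\log\lambda/\log\mu\in\mathbb Q$. Indeed, by \cite{HK}, the flows of
weights of the two factors in a finite index inclusion have a common finite
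extension.
\end{remark}

\begin{remark}
Our argument does not cover full $\mathrm{II}_1$ factors, such as the free
group factors. Property $\Gamma$ is used only in Lemma~\ref{lem:norming},
and we do not know whether Theorems~\ref{thm:II} and~\ref{thm:rep} hold
without it.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Alberti} P. M. Alberti, \emph{A note on the transition probability
over $C^*$-algebras}, Lett. Math. Phys. \textbf{7} (1983), 25--32.
\bibitem{AL} J. Arazy and J. Lindenstrauss, \emph{Some linear topological
properties of the spaces $C_p$ of operators on Hilbert space}, Compositio
Math. \textbf{30} (1975), 81--111.
\bibitem{BDH} M. Baillet, Y. Denizeau and J.-F. Havet, \emph{Indice d'une
esp\'erance conditionnelle}, Compositio Math. \textbf{66} (1988), 199--236.
\bibitem{Connes} A. Connes, \emph{Une classification des facteurs de type
III}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973), 133--252.
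\bibitem{CS} A. Connes and E. St{\o}rmer, \emph{Homogeneity of the state
space of factors of type $\mathrm{III}_1$}, J. Funct. Anal. \textbf{28}
(1978), 187--196.
\bibitem{CT} A. Connes and M. Takesaki, \emph{The flow of weights on
factors of type III}, T\^ohoku Math. J. \textbf{29} (1977), 473--575.
\bibitem{Dixmier} J. Dixmier, \emph{Quelques propri\'et\'es des suites
centrales dans les facteurs de type $\mathrm{II}_1$}, Invent. Math.
\textbf{7} (1969), 215--225.
\bibitem{GHZ} C. Gao, J. Huang and Y. Zhu, \emph{Banach isomorphism between
separable $L_p$-spaces, $1\le p\ne2<\infty$, associated with hyperfinite
type III von Neumann algebras}, arXiv:2611.13507.
\bibitem{HJX} U. Haagerup, M. Junge and Q. Xu, \emph{A reduction method for
noncommutative $L_p$-spaces and applications}, Trans. Amer. Math. Soc.
\textbf{362} (2010), 2125--2165.
\bibitem{HM} U. Haagerup and M. Musat, \emph{Classification of hyperfinite
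factors up to completely bounded isomorphism of their preduals}, J. Reine
Angew. Math. \textbf{630} (2009), 141--176.
\bibitem{HRS} U. Haagerup, H. P. Rosenthal and F. A. Sukochev, \emph{Banach
embedding properties of non-commutative $L^p$-spaces}, Mem. Amer. Math.
Soc. \textbf{163} (2003), no.~776.
\bibitem{HSt} U. Haagerup and E. St{\o}rmer, \emph{Equivalence of normal
states on von Neumann algebras and the flow of weights}, Adv. Math.
\textbf{83} (1990), 180--262.
\bibitem{HK} T. Hamachi and H. Kosaki, \emph{Index and flow of weights of
factors of type III}, Proc. Japan Acad. Ser. A \textbf{64} (1988), 11--13.
\bibitem{Hansen} F. Hansen, \emph{An operator inequality}, Math. Ann.
\textbf{246} (1980), 249--250.
\bibitem{HS} J. Huang and F. Sukochev, \emph{$L_p$-spaces,
$0<p\ne2<\infty$, associated with type III and semifinite von Neumann
algebras are not isomorphic}, arXiv:2610.11055.
\bibitem{Kalton} N. J. Kalton, \emph{The endomorphisms of $L_p$
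$(0\le p\le1)$}, Indiana Univ. Math. J. \textbf{27} (1978), 353--381.
\bibitem{Kosaki} H. Kosaki, \emph{Extension of Jones' theory on index to
arbitrary factors}, J. Funct. Anal. \textbf{66} (1986), 123--140.
\bibitem{PP} M. Pimsner and S. Popa, \emph{Entropy and index for
subfactors}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{19} (1986), 57--106.
\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces},
Handbook of the geometry of Banach spaces, Vol.~2, North-Holland, 2003,
1459--1517.
\bibitem{PW} W. Pusz and S. L. Woronowicz, \emph{Functional calculus for
sesquilinear forms and the purification map}, Rep. Math. Phys. \textbf{8}
(1975), 159--170.
\bibitem{Raynaud} Y. Raynaud, \emph{On ultrapowers of non commutative $L_p$
spaces}, J. Operator Theory \textbf{48} (2002), 41--68.
\bibitem{RX} Y. Raynaud and Q. Xu, \emph{On subspaces of non-commutative
$L_p$-spaces}, J. Funct. Anal. \textbf{203} (2003), 149--196.
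\bibitem{SX} F. A. Sukochev and Q. Xu, \emph{Embedding of non-commutative
$L^p$-spaces: $p<1$}, Arch. Math. \textbf{80} (2003), 151--164.
\bibitem{Takesaki} M. Takesaki, \emph{Theory of operator algebras II},
Springer, 2003.
\bibitem{Tomiyama} J. Tomiyama, \emph{On the projection of norm one in
$W^*$-algebras, III}, T\^ohoku Math. J. \textbf{11} (1959), 125--129.
\bibitem{Ueda} Y. Ueda, \emph{Amalgamated free product over Cartan
subalgebra}, Pacific J. Math. \textbf{191} (1999), 359--392.
\end{thebibliography}
\end{document}
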